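\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\AI}{\mathfrak{A}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\| #1\right\|}

\title{The Entropy of Reduced Density Matrices\\ in Antisymmetric Hilbert Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $k$-particle reduced density matrices $\rho_k$ of arbitrary states
of $N$ fermions. We show that their von Neumann entropy is at least
$\ln\binom Nk$ for all $k$ and $N$, and that for $1\le k\le N-1$ only Slater
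determinants attain this value. For $k=2$ this was conjectured by Carlen, Lieb
and Reuvers. Moreover, we prove their stronger conjecture
$\Tr\rho_2^2\le\binom N2^{-1}$. Both results rest on one inequality for tensors
with two antisymmetry conditions, whose constant comes from the least eigenvalue
of a Kneser graph. Finally, we apply the results to energies, entanglement and
low-rank approximation of fermionic wave functions.
\end{abstract}

{\bf Keywords:} Antisymmetry, Reduced density matrices, Entropy, Slater determinants.

\section{Introduction}\label{sect_intro}

A wave function of $N$ identical fermions changes its sign when two particles
are exchanged. Consequently, no group of particles is independent of the
remaining ones. It is a basic question how weak this forced dependence can be.

To make the question precise, let $H$ be a separable complex Hilbert space and
let $\Lambda^NH$ denote the antisymmetric subspace of $H^{\otimes N}$. A
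\emph{state} is a positive operator $\rho$ of trace one on $\Lambda^NH$. Tracing
out $N-k$ particles gives the \emph{reduced density matrix} $\rho_k$, which again
has trace one. We measure how mixed it is by the \emph{entropy}
$S(\rho_k)=-\Tr\rho_k\ln\rho_k$ and by the \emph{purity} $\Tr\rho_k^2$. For a
pure state, $S(\rho_k)$ is the entanglement between $k$ particles and the rest.
Jensen's inequality gives $S(\rho_k)\ge-\ln\Tr\rho_k^2$.

Let us look at three examples. The simplest states are the \emph{Slater
determinants}, i.e., the normalized antisymmetrizations of
$e_1\otimes\dots\otimes e_N$ with orthonormal $e_i$. In this case $\rho_k$ has
$\binom Nk$ equal non-zero eigenvalues, so that
\[
 S(\rho_k)=\ln\binom Nk \qquad\text{and}\qquad \Tr\rho_k^2=\binom Nk^{-1}.
\]
Carlen, Lieb and Reuvers \cite{CLR} conjectured that for $k=2$ no state has a
smaller entropy and, more strongly, that no state has a larger purity. The
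corresponding question for arbitrary $k$ is discussed in \cite{L17,R18,V25}.

For $k=1$ both claims follow from the bound $\rho_1\le1/N$, see Coleman
\cite{C63}. The second example shows that no such argument is available for
$k=2$. Let $N$ and $m\ge N$ be even, and antisymmetrize the $(N/2)$-th tensor
power of $\sum_{i\le m/2}e_{2i-1}\otimes e_{2i}$. For this \emph{pairing state}
Yang \cite{Y62} found that $\rho_2$ has the eigenvalue
\begin{equation}\label{yang}
 \frac{m-N+2}{m(N-1)}.
\end{equation}
For large $m$ this is about $N/2$ times the eigenvalue of a Slater determinant.
Hence a proof has to show that large eigenvalues are always compensated by small
ones.

As a last example, take an equal superposition of $r$ Slater determinants which
are built from mutually orthogonal sets of vectors. Then
$S(\rho_k)=\ln\binom Nk+\ln r$ for $1\le k\le N-1$. The entropy is larger, but
for $1\le k\le N-2$ the increments $S(\rho_{k+1})-S(\rho_k)$ are the same as for
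a single determinant. We will see that, up to the middle $k\approx N/2$, these
increments are the smallest possible ones.

Our notation follows the treatment of antisymmetry in Weimar \cite{W12}. There
the antisymmetrizer is used to pass from arbitrary multi-indices to increasing
ones, also for tensors which are antisymmetric only within a set $I$ of
coordinates and within its complement. This reduction gains factorials in sums
of eigenvalues and leads to tractability results. A similar reduction applies to
the \emph{positions} of the particles. The signed permutations of a tensor with
two antisymmetry conditions are indexed by increasing multi-indices, i.e., by
subsets. This makes the spectrum of the Kneser graph available, and we gain the
factor $(N-k)/(k+1)$ in the step from $k$ to $k+1$ particles.

Some further ingredients have predecessors. Christiansen \cite{C24} bounded
$\Tr\rho_2^2$ by means of the Cauchy--Schwarz inequality and an anticommutator.
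Section~\ref{sect_purity} begins in the same way, and our
Proposition~\ref{prop_key} takes the place of his anticommutator estimate. The
eigenvalues of the Kneser graph were used by Lov\'asz \cite{L79} to prove the
Erd\H{o}s--Ko--Rado theorem, and related eigenvalue bounds were applied to
Majorana operators by Hastings and O'Donnell \cite{HO22}. The passage from
operator inequalities to entropies by a relative modular operator goes back to
Petz \cite{P86}. The form we use is close to that of Lin, Kim and Hsieh
\cite{LKH}.

Section~\ref{sect_antisym} collects the facts on antisymmetric tensors. In
Section~\ref{sect_entropy} we prove the entropy bound, and
Section~\ref{sect_purity} deals with the purity. Applications are given in
Section~\ref{sect_wave}. The proofs of three elementary lemmas are postponed to
the appendix. Our main results can be summarized as follows.

\begin{thm}
Let $\rho$ be any state on $\Lambda^NH$.
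\begin{itemize}
\item We have $S(\rho_k)\ge\ln\binom Nk$ for $0\le k\le N$. If $1\le k\le N-1$,
then equality holds iff $\rho$ is a Slater determinant.
\item If $2k+1\le N$, then $S(\rho_{k+1})\ge S(\rho_k)+\ln\frac{N-k}{k+1}$.
\item If $N\ge2$, then $\Tr\rho_2^2\le\binom N2^{-1}$. For $N\ge3$ equality
holds iff $\rho$ is a Slater determinant.
\end{itemize}
\end{thm}

\noindent For comparison, the strongest earlier results known to us are the
following.
\begin{itemize}
\item Christiansen \cite{C24} proved $\Tr\rho_2^2\le5/(N-1)^2$, which for large
$N$ is $5/2$ times the conjectured bound.
\item Visconti \cite{V25} proved $\Tr\rho_k^2\le C_kN^{-k}$. This determines the
minimal entropy up to an additive constant depending on $k$.
\item Lemm \cite{L17} showed that $k\mapsto S(\rho_k)$ is concave and
non-decreasing up to the middle, and he gave lower bounds which depend on
$\dim H$.
\end{itemize}

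\section{Tensors with two antis\-ym\-metry conditions}\label{sect_antisym}

Let $E$ be a further Hilbert space. We call the $n$ copies of $H$ in
$H^{\otimes n}\otimes E$ \emph{slots}. For a permutation $\pi$ of the slots, let
$T_\pi$ be the operator which moves slot $i$ to slot $\pi(i)$ and multiplies by
the sign of $\pi$. It acts trivially on $E$, and $\pi\mapsto T_\pi$ is a unitary
representation. For a set $I$ of slots, let $\Sy_I$ be the group of permutations
which fix all slots outside $I$. The \emph{antisymmetrizer}
\[
 \AI_I=\frac1{\#\Sy_I}\sum_{\pi\in\Sy_I}T_\pi
\]
is the orthogonal projection onto the \emph{$I$-antisymmetric} vectors, i.e.,
onto those which are fixed by $T_\pi$ for all $\pi\in\Sy_I$. If $(e_i)$ is an
orthonormal basis of $H$, then the Slater determinants
\begin{equation}\label{basis}
 \xi_j=\sqrt{N!}\;\AI_{\{1,\dots,N\}}(e_{j_1}\otimes\dots\otimes e_{j_N}),
 \qquad j_1<\dots<j_N,
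\end{equation}
form an orthonormal basis of $\Lambda^NH$, cf.\ \cite[Lemma 2]{W12}.

Now fix a set $I$ of $K$ slots and put $M=n-K$. We assume $M\ge K$. Let $v$ be
antisymmetric with respect to both $I$ and $I^C$. For $0\le r\le K$ define
\[
 g_v(r)=\ip{v}{T_\pi v},\qquad\text{where $\pi$ satisfies }\#(I\cap\pi(I))=r.
\]
Let $\mathsf A_r$ be the matrix, indexed by the $K$-element sets of slots, whose
entry $(J,J')$ is one if $\#(J\cap J')=r$ and zero otherwise. All its row sums
equal $d_r=\binom Kr\binom M{K-r}$.

\begin{lemma}\label{lem_orbit}
The numbers $g_v(r)$ are real and do not depend on the choice of $\pi$.
Moreover, there is a vector
$\mathbf v\in\mathbb C^{\binom nK}\otimes H^{\otimes n}\otimes E$ with
$\norm{\mathbf v}=\norm v$ such that
\[
 d_r\,g_v(r)=\ip{\mathbf v}{(\mathsf A_r\otimes1)\mathbf v}
 \qquad\text{for all } 0\le r\le K.
\]
\end{lemma}

The matrix $\mathsf A_0$ is the adjacency matrix of the \emph{Kneser graph}. It
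is a classical fact that its eigenvalues are
\begin{equation}\label{kneser}
 (-1)^i\binom{M-i}{K-i},\qquad i=0,\dots,K,
\end{equation}
where $i=0$ belongs to the constant vector and $i\ge1$ to its orthogonal
complement; see \cite{L79} or \cite[Section 9.4]{GR01}. The moduli of these
numbers are non-increasing in $i$. Hence, for $K\ge1$, the spectrum of
$\mathsf A_0/d_0$ is contained in $[-K/M,1]$. By Lemma~\ref{lem_orbit} this gives
the following estimate.

\begin{lemma}\label{lem_kneser}
Let $1\le K\le M$, let $v$ be as above, and let $\pi(I)\cap I=\emptyset$. Then
\[
 -\frac KM\norm v^2\le\ip v{T_\pi v}\le\norm v^2 .
\]
\end{lemma}

Note that the two bounds have different sizes. We now use this to prove the
inequality on which the rest of the paper is based. Every state $\rho$ on
$\Lambda^NH$ is the partial trace over $E$ of a unit vector
$\Psi\in\Lambda^NH\otimes E$, for a suitable separable $E$. We call $\Psi$ a
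\emph{purification} of $\rho$, and we set $\rho_0=1$.

\begin{prop}\label{prop_key}
Let $k\ge0$, $N\ge2k+1$, and let $\Psi$ be a purification of $\rho$. Put
\[
 A=\{1,\dots,k\},\qquad C=\{k+2,\dots,2k+1\},
\]
and let $\tau$ be the permutation which exchanges $i$ and $i+k+1$ for all
$i\in A$. Let $X$ be a Hilbert--Schmidt operator on the slots $1,\dots,k+1$ with
$X=X\AI_{\{1,\dots,k+1\}}$. Then
\begin{equation}\label{key}
 -\Tr[XX^*(\rho_k\otimes1)]\ \le\ \ip{X\Psi}{T_\tau X\Psi}\ \le\
 \frac{k+1}{N-k}\,\Tr[XX^*(\rho_k\otimes1)].
\end{equation}
\end{prop}

\begin{proof}
All three terms are homogeneous of degree two in $\Psi$, and they are continuous
in $\Psi$ and in $X$ with respect to the Hilbert--Schmidt norm. By compressing
every slot with the same finite-rank projection we may therefore assume
$\dim H<\infty$.

\emph{Step 1.} Let $(e_p)$ be an orthonormal basis of $H$. We expand with respect
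to slot $k+1$,
\[
 X=\sum_{p,q}X_{pq}\otimes|e_p\rangle\langle e_q|,\qquad
 \Psi=\sum_q\Psi_q\otimes e_q^{(k+1)},
\]
where the superscript indicates the slot. For an operator $Y$ on $H^{\otimes k}$,
let $Y^A$ and $Y^C$ denote its action on the slots in $A$ and in $C$,
respectively. Then $T_\tau Y^A=Y^CT_\tau$ and $T_\tau\Psi_q=\Psi_q$. Operators on
$A$ commute with operators on $C$. Hence
\begin{equation}\label{move}
 \ip{X\Psi}{T_\tau X\Psi}
 =\sum_{p,q,r}\ip{X_{pq}^A\Psi_q}{X_{pr}^C\Psi_r}
 =\sum_{p,q,r}\ip{(X_{pr}^C)^*\Psi_q}{(X_{pq}^A)^*\Psi_r}.
\end{equation}

\emph{Step 2.} We add a new slot with the label $0$. Let $v_p$ be the result of
applying $X^*$ to $\Psi\otimes e_p^{(0)}$ in the slots $1,\dots,k,0$. That is,
\[
 v_p=\sum_{q,r}(X_{pq}^A)^*\Psi_r\otimes e_q^{(0)}\otimes e_r^{(k+1)}.
\]
From the definition of $\rho_k$ we obtain
\begin{equation}\label{vnorm}
 \sum_p\norm{v_p}^2=\Tr[XX^*(\rho_k\otimes1)].
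\end{equation}
Let $\sigma$ be the product of $\tau$ and the transposition of $0$ and $k+1$.
This transposition contributes a minus sign, so that
\[
 T_\sigma v_p=-\sum_{q,r}(X_{pr}^C)^*\Psi_q\otimes e_q^{(0)}\otimes e_r^{(k+1)}.
\]
A comparison with \eqref{move} shows that
\begin{equation}\label{flip}
 \ip{X\Psi}{T_\tau X\Psi}=-\sum_p\ip{T_\sigma v_p}{v_p}.
\end{equation}

\emph{Step 3.} The range of $X^*$ consists of antisymmetric tensors. Thus $v_p$
is antisymmetric with respect to $I=A\cup\{0\}$. It is also antisymmetric with
respect to $I^C=\{k+1,\dots,N\}$, because $X^*$ does not act on these slots.
Moreover, $\sigma(I)\cap I=\emptyset$. We apply Lemma~\ref{lem_kneser} with
$K=k+1$ and $M=N-k$ to each $v_p$. Together with \eqref{vnorm} and \eqref{flip}
this proves \eqref{key}.
\end{proof}

If $\Psi$ is a Slater determinant and $X$ is the projection onto
$\ran\rho_{k+1}$, then the upper bound in \eqref{key} is an equality. For the
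next section it is essential that the range of $X$ is not required to be
antisymmetric.

We close this section with a quantitative form of Coleman's bound.

\begin{lemma}\label{lem_one}
Let $n_1\ge n_2\ge\dots$ be the eigenvalues of $N\rho_1$. Then $0\le n_i\le1$,
and there is a Slater determinant $\Theta$ such that
\[
 1-\ip\Theta{\rho\Theta}\le\sum_in_i(1-n_i)\le N\,(S(\rho_1)-\ln N).
\]
\end{lemma}

\section{Minimal entropy}\label{sect_entropy}

\subsection{Notation and the main result}

We abbreviate $S_k=S(\rho_k)\in[0,\infty]$. The main result reads as follows.

\begin{theorem}\label{thm_entropy}
Let $\rho$ be a state on $\Lambda^NH$.
\begin{itemize}
\item[(i)] For all $k\ge0$ with $2k+1\le N$ we have
\begin{equation}\label{increment}
 S_{k+1}\ge S_k+\ln\frac{N-k}{k+1}.
\end{equation}
\item[(ii)] For $1\le k\le N-1$ we have, with $\Theta$ from Lemma~\ref{lem_one},
\[
 S_k-\ln\binom Nk\ \ge\ S_1-\ln N\ \ge\ \frac{1-\ip\Theta{\rho\Theta}}N\ \ge\ 0 .
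\]
In particular, $S_k=\ln\binom Nk$ iff $\rho$ is a Slater determinant.
\end{itemize}
\end{theorem}

Let us add some remarks. No purity of $\rho$ and no bound on $\dim H$ is assumed.
For $k\in\{0,N\}$ the bound $S_k\ge\ln\binom Nk=0$ is trivial. The range of $k$
in (i) cannot be enlarged, because pure states satisfy $S_k=S_{N-k}$, and so the
reverse inequality holds for them if $2k+1>N$. Finally, part (ii) shows that a
state whose entropy is close enough to the minimum is close to a Slater
determinant.

\subsection{Proof of Theorem 1}

We will rewrite \eqref{key} as $-\Delta\le\Phi\le\Delta/c$, where
$c=(N-k)/(k+1)$ and where $\ln\Delta$ has the expectation $S_{k+1}-S_k$. If
$\Phi$ were positive, the operator monotonicity of the logarithm would finish the
proof. But $\Phi$ has negative eigenvalues in general. The next proposition shows
that they do no harm as long as they are not below $-1/c$.

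\begin{prop}\label{prop_log}
Let $c\ge1$. Let $\Delta$ and $\Phi$ be self-adjoint operators on a
finite-dimensional Hilbert space such that $\Delta$ is positive definite and
\begin{equation}\label{four}
 -\frac1c\le\Phi\le1,\qquad -\Delta\le\Phi\le\frac1c\,\Delta .
\end{equation}
Then every unit vector $\Psi$ with $\Phi\Psi=\Psi$ satisfies
$\ip\Psi{(\ln\Delta)\Psi}\ge\ln c$.
\end{prop}

\begin{proof}
For a self-adjoint operator $R$ we write $R[y]=\ip y{Ry}$. For $s>0$ let
\[
 e(s)=(\Delta+s)^{-1}[\Psi]-\frac1{c+s}.
\]
This function is bounded, and $e(s)=O(s^{-2})$ as $s\to\infty$. By the spectral
theorem,
\begin{equation}\label{integral}
 \ln c-(\ln\Delta)[\Psi]=\int_0^\infty e(s)\,ds
 =\int_0^1\left(e(t)+t^{-2}e(1/t)\right)dt .
\end{equation}
We show that the last integrand is non-positive.

\emph{Step 1.} Put $f_s=(c+s)(\Delta+s)^{-1}\Psi$ and $y_s=f_s-\Psi$. With
$\gamma=(\Delta+s)^{-1}[\Psi]$ we have $\ip\Psi{f_s}=(c+s)\gamma$ and
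$(\Delta+s)[f_s]=(c+s)^2\gamma$. Since $(c\Phi+s)\Psi=(c+s)\Psi$, we also have
\[
 (c\Phi+s)[y_s]=(c\Phi+s)[f_s]-2(c+s)^2\gamma+(c+s).
\]
Therefore,
\begin{equation}\label{es}
 -(c+s)^2e(s)=(\Delta-c\Phi)[f_s]+(c\Phi+s)[y_s].
\end{equation}
By \eqref{four} this implies
\begin{equation}\label{large}
 e(s)\le0\qquad\text{for all } s\ge1 .
\end{equation}

\emph{Step 2.} Fix $t\in(0,1)$ and write $y=y_t$ and $z=y_{1/t}$. We use the
positive weights
\[
 p=\frac{ct+1}{(c+1)(1+t)}\qquad\text{and}\qquad q=\frac{c+t}{(c+1)(1+t)},
\]
which satisfy
\begin{equation}\label{pq}
 p+q=1\qquad\text{and}\qquad cp-q=t\,(cq-p).
\end{equation}
For every self-adjoint $R$ we have $pR[a]+qR[b]=R[pa+qb]+pq\,R[a-b]$. We take
$R=\Delta-c\Phi$. Then \eqref{four} gives both $R\ge0$ and $R\ge-(c+1)\Phi$, and
hence
\[
 pR[f_t]+qR[f_{1/t}]\ \ge\ pq\,R[y-z]\ \ge\ -(c+1)\,pq\,\Phi[y-z].
\]
Combining this with \eqref{es} for $s=t$ and $s=1/t$, we obtain
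\begin{align}
 &-p\,(c+t)^2e(t)-q\,(c+1/t)^2e(1/t)\notag\\
 &\qquad\ge p\,(c\Phi+t)[y]+q\,(c\Phi+1/t)[z]-(c+1)\,pq\,\Phi[y-z]\label{line1}\\
 &\qquad=\frac{pq}t\,(1+c\Phi)[ty+z]+\frac1t\,(1-\Phi)[pty-qz].\label{line2}
\end{align}
To check the last identity, expand both sides and use \eqref{pq}. Each of
\eqref{line1} and \eqref{line2} equals
\[
 pt\norm y^2+\frac qt\norm z^2+p(cp-q)\,\Phi[y]+q(cq-p)\,\Phi[z]
 +2(c+1)\,pq\operatorname{Re}\ip y{\Phi z}.
\]
By \eqref{four}, the expression \eqref{line2} is non-negative. Inserting the
values of $p$ and $q$ we arrive at
\[
 (c+t)\,e(t)+(ct+1)\,t^{-2}e(1/t)\le0 .
\]

\emph{Step 3.} The last inequality and \eqref{large} yield
\[
 e(t)+t^{-2}e(1/t)\le\frac{(c-1)(1-t)}{c+t}\;t^{-2}e(1/t)\le0 .
\]
In view of \eqref{integral} the proof is complete.
\end{proof}

The following lemma allows us to work in finite dimensions.

\begin{lemma}\label{lem_approx}
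For every state $\rho$ on $\Lambda^NH$ there are states $\rho^{(m)}$ on
$\Lambda^NH_m$, with finite-dimensional subspaces $H_m\subset H$, such that
$S(\rho^{(m)}_k)\to S(\rho_k)$ in $[0,\infty]$ for all $k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_entropy}]
By Lemma~\ref{lem_approx} it suffices to prove \eqref{increment} and the first
inequality in (ii) for $\dim H<\infty$. Let $\Psi\in\Lambda^NH\otimes E$ be a
purification of $\rho$ with $\dim E<\infty$.

\emph{Step 1.} Let $2k+1\le N$ and put $c=(N-k)/(k+1)\ge1$. Consider the Schmidt
decomposition
\[
 \Psi=\sum_i\sqrt{\lambda_i}\;u_i\otimes w_i,\qquad\lambda_i>0,
\]
where the $u_i$ live on the slots $1,\dots,k+1$, and the $w_i$ on the remaining
slots and $E$. Then $\rho_{k+1}=\sum_i\lambda_i|u_i\rangle\langle u_i|$, and so
$u_i\in\Lambda^{k+1}H$. Put $\omega=\sum_i\lambda_i|w_i\rangle\langle w_i|$. The
space
\[
 \X=\ran\rho_k\otimes H\otimes\ran\omega
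\]
contains $\Psi$. On $\X$ we define the positive definite operator
$\Delta=\rho_k\otimes1\otimes\omega^{-1}$. Since $S(\omega)=S_{k+1}$, we have
\begin{equation}\label{logdelta}
 \ip\Psi{(\ln\Delta)\Psi}=S_{k+1}-S_k .
\end{equation}
Let $\Phi$ be the compression of $T_\tau$ to $\X$, with $\tau$ as in
Proposition~\ref{prop_key}. It is a self-adjoint contraction, and
$\Phi\Psi=\Psi$.

\emph{Step 2.} We verify \eqref{four}. Every $y\in\X$ can be written as
$y=\sum_iy_i\otimes w_i$ with $y_i\in\ran\rho_k\otimes H$. The operator
$X=\sum_i\lambda_i^{-1/2}|y_i\rangle\langle u_i|$ is admissible in
Proposition~\ref{prop_key}. It satisfies $X\Psi=y$ and
\[
 \Tr[XX^*(\rho_k\otimes1)]=\sum_i\lambda_i^{-1}\ip{y_i}{(\rho_k\otimes1)y_i}
 =\ip y{\Delta y}.
\]
Hence \eqref{key} states that $-\Delta\le\Phi\le\Delta/c$.

It remains to show $\Phi\ge-1/c$. For $k=0$ we have $\Phi=1$, so let $k\ge1$.
Every $y\in\X$ is antisymmetric with respect to $A$ and with respect to
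$\{k+2,\dots,N\}$, because the vectors in $\ran\rho_k$ and in $\ran\omega$ have
these properties. We regard slot $k+1$ as a part of $E$ and apply
Lemma~\ref{lem_kneser} with $K=k$ and $M=N-k-1$. This gives
\[
 \Phi\ge-\frac k{N-k-1}\ge-\frac{k+1}{N-k}=-\frac1c ,
\]
where the second inequality is equivalent to $N\ge2k+1$. Now (i) follows from
Proposition~\ref{prop_log} and \eqref{logdelta}.

\emph{Step 3.} Since $\binom N{k+1}=\frac{N-k}{k+1}\binom Nk$, part (i) says that
$S_k-\ln\binom Nk$ is non-decreasing for $k\le(N+1)/2$. This proves the first
inequality in (ii) for $k\le N/2$. For $N/2<k\le N-1$ we use weak monotonicity,
which is an equivalent form of strong subadditivity \cite{LR73}. It states that
every state on three systems $P,Q,R$ satisfies
$S(PQ)+S(QR)\ge S(P)+S(R)$. Let $P$ and $R$ consist of $N-k$ particles each, and
let $Q$ consist of the remaining $2k-N$ particles. Then we get $S_k\ge S_{N-k}$,
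and the claim follows from the case already treated.

The second inequality in (ii) is Lemma~\ref{lem_one}, which holds for arbitrary
$H$. Finally, $\ip\Theta{\rho\Theta}=1$ forces
$\rho=|\Theta\rangle\langle\Theta|$.
\end{proof}

\section{Maximal purity}\label{sect_purity}

In this section we use Proposition~\ref{prop_key} with $k=1$. For $N=2$ the bound
$\Tr\rho_2^2\le1$ is trivial, so we assume $N\ge3$.

\subsection{Preliminaries}

By \eqref{yang}, the operator $\rho_2$ may have large eigenvalues. The next lemma
shows that this can happen only in directions where $\rho_1\otimes1$ is small.

\begin{lemma}\label{lem_pair}
For every unit vector $u\in\Lambda^2H$ we have
\[
 \ip u{\rho_2u}+\frac{2(N-2)}{N-1}\ip u{(\rho_1\otimes1)u}\le\frac2N .
\]
Equality implies $\ip u{(\rho_1\otimes1)u}=1/N$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a purification of $\rho$. We apply Lemma~\ref{lem_orbit} to
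$v=u\otimes\Psi$ with $K=2$ and $M=N$. Exchanging both slots of $u$, or one slot
of $u$, with slots of $\Psi$ gives
\[
 g_v(0)=\ip u{\rho_2u}\qquad\text{and}\qquad g_v(1)=-\ip u{(\rho_1\otimes1)u}.
\]
By \eqref{kneser}, the matrix $\mathsf A_0$ has the eigenvalues $\binom N2$,
$-(N-1)$ and $1$. The sum $\mathsf A_0+\mathsf A_1+1$ is the all-ones matrix.
Hence $\mathsf A_1$ acts on the corresponding eigenspaces as $2N$, $N-2$ and
$-2$. Let $a_0,a_1,a_2$ be the squared norms of the components of $\mathbf v$ in
these eigenspaces, so that $a_0+a_1+a_2=1$. Since $d_0=\binom N2$ and $d_1=2N$,
we obtain
\[
 g_v(0)=a_0-\frac2N\,a_1+\frac2{N(N-1)}\,a_2,\qquad
 g_v(1)=a_0+\frac{N-2}{2N}\,a_1-\frac1N\,a_2 .
\]
Therefore,
\[
 g_v(0)-\frac{2(N-2)}{N-1}\,g_v(1)
 =-\frac{N-3}{N-1}\,a_0-\left(\frac2N+\frac{(N-2)^2}{N(N-1)}\right)a_1
 +\frac2N\,a_2\le\frac2N .
\]
Equality requires $a_2=1$, and then $g_v(1)=-1/N$.
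\end{proof}

\subsection{Two-body operators}

Let $B$ be a self-adjoint Hilbert--Schmidt operator on $\Lambda^2H$. We extend it
by zero to $H^{\otimes2}$ and write $B_{ij}=B_{ji}$ for its action on the slots
$i$ and $j$.

\begin{prop}\label{prop_twobody}
The operator $W=\sum_{i<j}B_{ij}$ on $\Lambda^NH$ satisfies
\[
 \norm W^2\le\binom N2\Tr B^2 .
\]
\end{prop}

\begin{proof}
Let $\rho$ be any state and $\Psi$ a purification of it. We have
$W\Psi=\frac12\sum_i\chi_i$ with $\chi_i=\sum_{j\ne i}B_{ij}\Psi$. By
antisymmetry all $\chi_i$ have the same norm, and
\[
 \norm{\chi_2}^2=(N-1)\norm{B_{12}\Psi}^2+(N-1)(N-2)\ip{B_{12}\Psi}{B_{32}\Psi}.
\]
Here $\norm{B_{12}\Psi}^2=\Tr[B^2\rho_2]$. Moreover, $B_{32}\Psi=T_\tau B_{12}\Psi$
for the transposition $\tau$ of $1$ and $3$. Thus Proposition~\ref{prop_key} with
$k=1$ gives
\[
 \ip{B_{12}\Psi}{B_{32}\Psi}\le\frac2{N-1}\Tr[B^2(\rho_1\otimes1)].
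\]
From $\norm{W\Psi}\le\frac N2\norm{\chi_2}$ we conclude
\begin{equation}\label{chain}
 \norm{W\Psi}^2\le\frac{N^2(N-1)}4
 \Tr\left[B^2\left(\rho_2+\frac{2(N-2)}{N-1}\,\rho_1\otimes1\right)\right]
 \le\binom N2\Tr B^2 .
\end{equation}
In the last step we applied Lemma~\ref{lem_pair} to each eigenvector of $B$ with
a non-zero eigenvalue.
\end{proof}

The constant is attained by the projection onto $\Lambda^2V$, where $V\subset H$
has dimension $N$. We summarize the outcome for the purity in the following
theorem.

\begin{theorem}\label{thm_purity}
Let $N\ge3$ and let $\rho$ be a state on $\Lambda^NH$. Then
\[
 \Tr\rho_2^2\le\binom N2^{-1},
\]
with equality iff $\rho$ is a Slater determinant.
\end{theorem}

\begin{proof}
We take $B=\rho_2$. Then $\ip\Psi{W\Psi}=\binom N2\Tr\rho_2^2$, and \eqref{chain}
gives
\[
 \binom N2^2\left(\Tr\rho_2^2\right)^2\le\norm{W\Psi}^2\le\binom N2\Tr\rho_2^2 .
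\]
This is the claimed bound. Suppose that it is attained. Then equality holds in
Lemma~\ref{lem_pair} for every eigenvector of $\rho_2$ with a non-zero
eigenvalue. Hence $\Tr\rho_1^2=\Tr[\rho_2(\rho_1\otimes1)]=1/N$, i.e.,
$\sum_in_i(1-n_i)=0$. By Lemma~\ref{lem_one}, $\rho$ is a Slater determinant.
\end{proof}

\begin{rem}
The R\'enyi entropy $S^{(\alpha)}(\rho_2)=(1-\alpha)^{-1}\ln\Tr\rho_2^\alpha$ is
non-increasing in $\alpha$. So Slater determinants minimize it for all $N$ if
$0<\alpha\le2$. This range cannot be enlarged. Indeed, let $\alpha>2$ and let
$m\to\infty$ in \eqref{yang}. Then the limit superior of $S^{(\alpha)}(\rho_2)$
is at most $\frac\alpha{\alpha-1}\ln(N-1)$, which is smaller than $\ln\binom N2$
for large even $N$.
\end{rem}

\begin{rem}
The purity is convex, and pure states satisfy $\Tr\rho_k^2=\Tr\rho_{N-k}^2$.
Hence the bound $\Tr\rho_k^2\le\binom Nk^{-1}$ holds for $k\le2$ and for
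$k\ge N-2$. We do not decide it for $3\le k\le N-3$.
Theorem~\ref{thm_entropy} does not depend on this question.
\end{rem}

\section{Application: wave functions}\label{sect_wave}

For electrons one takes $H=L_2(\mathbb R^3)\otimes\mathbb C^2$, so that a wave
function $\Psi(y_1,\dots,y_N)$ depends on the positions and spins of $N$
particles. Our results hold for every such function, without any assumption on
its smoothness. We describe three consequences.

The first one concerns energies. Let $h$ be a self-adjoint operator on
$\Lambda^kH$ with $Z=\Tr e^{-\beta h}<\infty$ for some $\beta>0$. If $h$ acts on
each set of $k$ particles, then the total energy of a state is
$\binom Nk\Tr[\rho_kh]$. The Gibbs inequality
$S(\rho_k)\le\beta\Tr[\rho_kh]+\ln Z$ and Theorem~\ref{thm_entropy} give
\[
 \binom Nk\Tr[\rho_kh]\ \ge\ \frac1\beta\binom Nk\left(\ln\binom Nk-\ln Z\right).
\]
Thus the ground state energy of $N$ fermions is bounded from below in terms of a
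$k$-particle partition function. The bound becomes sharp if $h$ vanishes on
$\Lambda^kV$, with $\dim V=N$, and tends to infinity on the orthogonal
complement.

The second consequence concerns entanglement. The entanglement of formation of
$\rho$ between $k$ particles and the rest is the infimum of the average of
$S(\rho_k)$ over all decompositions of $\rho$ into pure states. All these pure
states are antisymmetric. Hence the entanglement of formation is at least
$\ln\binom Nk$. Theorem~\ref{thm_entropy} also determines the minimal output
entropy of the channel $\rho\mapsto\rho_k$. If $\dim H=m$, then no output has an
entropy above $\ln\binom mk$, and so the one-shot Holevo capacity of this channel
equals
\[
 \ln\binom mk-\ln\binom Nk .
\]
It is attained by the uniform distribution on the basis \eqref{basis}.

Finally, we turn to approximation. Suppose that a normalized wave function $\Psi$
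is approximated in $L_2$, with error $\varepsilon<1$, by a sum
\[
 \sum_{i=1}^rf_i(y_1,y_2)\,g_i(y_3,\dots,y_N).
\]
Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $\rho_2$. The best
approximation of this form is the truncated singular value decomposition, and
therefore
$1-\varepsilon^2\le\lambda_1+\dots+\lambda_r\le(r\Tr\rho_2^2)^{1/2}$. Now
Theorem~\ref{thm_purity} yields
\[
 r\ge(1-\varepsilon^2)^2\binom N2 .
\]
For small $\varepsilon$, no wave function can thus be approximated with
substantially fewer products than are needed to represent a Slater determinant
exactly.

\begin{thebibliography}{99}
\bibitem{CLR} E.~A. Carlen, E.~H. Lieb and R.~Reuvers. Entropy and entanglement
bounds for reduced density matrices of fermionic states. \emph{Comm. Math. Phys.}
344 (2016), 655--671.
\bibitem{C24} M.~R. Christiansen. Hilbert--Schmidt estimates for fermionic 2-body
operators. \emph{Comm. Math. Phys.} 405 (2024).
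\bibitem{C63} A.~J. Coleman. Structure of fermion density matrices. \emph{Rev.
Mod. Phys.} 35 (1963), 668--686.
\bibitem{GR01} C.~Godsil and G.~Royle. \emph{Algebraic Graph Theory}. Springer,
New York, 2001.
\bibitem{HO22} M.~B. Hastings and R.~O'Donnell. Optimizing strongly interacting
fermionic Hamiltonians. In \emph{Proc. 54th ACM Symposium on Theory of
Computing}, 2022.
\bibitem{L17} M.~Lemm. On the entropy of fermionic reduced density matrices.
Preprint, 2017.
\bibitem{LR73} E.~H. Lieb and M.~B. Ruskai. Proof of the strong subadditivity of
quantum-mechanical entropy. \emph{J. Math. Phys.} 14 (1973), 1938--1941.
\bibitem{LKH} T.-C. Lin, I.~H. Kim and M.-H. Hsieh. A new operator extension of
strong subadditivity of quantum entropy. \emph{Lett. Math. Phys.} 113 (2023).
\bibitem{L79} L.~Lov\'asz. On the Shannon capacity of a graph. \emph{IEEE Trans.
Inform. Theory} 25 (1979), 1--7.
\bibitem{P86} D.~Petz. Quasi-entropies for finite quantum systems. \emph{Rep.
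Math. Phys.} 23 (1986), 57--65.
\bibitem{R18} R.~Reuvers. An algorithm to explore entanglement in small systems.
\emph{Proc. R. Soc. A} 474 (2018).
\bibitem{V25} F.~L.~A. Visconti. Hilbert--Schmidt norm estimates for fermionic
reduced density matrices. Preprint, 2025.
\bibitem{W12} M.~Weimar. The complexity of linear tensor product problems in
(anti-) symmetric Hilbert spaces. Extended version, arXiv, 2011; see also
\emph{J. Approx. Theory} 164 (2012), 1345--1368.
\bibitem{Y62} C.~N. Yang. Concept of off-diagonal long-range order and the
quantum phases of liquid He and of superconductors. \emph{Rev. Mod. Phys.} 34
(1962), 694--704.
\end{thebibliography}

\section*{Appendix}

\subsection*{Proof of Lemma~\ref{lem_orbit} in Section~\ref{sect_antisym}}

\begin{proof}
For a set $J$ of $K$ slots, choose $\pi$ with $\pi(I)=J$ and put $v_J=T_\pi v$.
If $\pi'$ is another choice, then $\pi^{-1}\pi'\in\Sy_I\Sy_{I^C}$, and so $v_J$
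is well defined. We have $T_\pi v_J=v_{\pi(J)}$ for all $\pi$ and $J$. The
permutations act transitively on the ordered pairs $(J,J')$ with
$\#(J\cap J')=r$. Hence $\ip{v_J}{v_{J'}}=g_v(r)$ for every such pair, and
exchanging $J$ and $J'$ shows that this number is real. Let $(\delta_J)$ be the
standard basis of $\mathbb C^{\binom nK}$ and put
\[
 \mathbf v=\binom nK^{-1/2}\sum_J\delta_J\otimes v_J .
\]
Then $\norm{\mathbf v}=\norm v$. Since $\mathsf A_r$ has $\binom nKd_r$ entries
equal to one, we get $\ip{\mathbf v}{(\mathsf A_r\otimes1)\mathbf v}=d_rg_v(r)$.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem_one} in Section~\ref{sect_antisym}}

\begin{proof}
Choose an orthonormal basis $(e_i)$ of eigenvectors of $\rho_1$ such that
$e_1,\dots,e_N$ belong to the $N$ largest eigenvalues, and number the $n_i$
accordingly. The numbers $p_j=\ip{\xi_j}{\rho\,\xi_j}$, with $\xi_j$ from
\eqref{basis}, are non-negative and sum to one. Furthermore, $n_i$ is the sum of
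$p_j$ over all $j$ which contain the index $i$. Hence $0\le n_i\le1$. Since
$\sum_in_i=N$, we can define
\[
 \delta=\sum_{i>N}n_i=\sum_{i\le N}(1-n_i).
\]
Let $\Theta=\xi_{(1,\dots,N)}$. Every other $j$ contains an index larger than
$N$, and so $1-\ip\Theta{\rho\Theta}\le\delta$. On the other hand,
\[
 \sum_in_i(1-n_i)\ge n_N\sum_{i\le N}(1-n_i)+(1-n_N)\sum_{i>N}n_i=\delta .
\]
Finally, $N(S(\rho_1)-\ln N)=-\sum_in_i\ln n_i\ge\sum_in_i(1-n_i)$.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem_approx} in Section~\ref{sect_entropy}}

\begin{proof}
Let $Q_m$ be finite-rank projections on $H$ which increase to the identity, and
put $H_m=\ran Q_m$. The operators
$\tilde\rho^{(m)}=Q_m^{\otimes N}\rho\,Q_m^{\otimes N}$ converge to $\rho$ in
trace norm. In particular, their traces $t_m$ tend to one. For large $m$ we set
$\rho^{(m)}=\tilde\rho^{(m)}/t_m$.

Fix $k$. Let $\lambda_i^{(m)}$ and $\lambda_i$ be the non-increasingly ordered
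eigenvalues of $\tilde\rho_k^{(m)}$ and $\rho_k$. Then
$\lambda_i^{(m)}\to\lambda_i$ for every $i$. Moreover,
$\tilde\rho^{(m)}_k\le Q_m^{\otimes k}\rho_kQ_m^{\otimes k}$, and the min-max
principle gives $\lambda_i^{(m)}\le\lambda_i$. The function $\eta(x)=-x\ln x$ is
increasing on $[0,1/e]$, and $\lambda_i\le1/3<1/e$ for $i\ge3$. Thus
$\eta(\lambda_i^{(m)})\le\eta(\lambda_i)$ for $i\ge3$. Together with Fatou's
lemma this shows that $\sum_i\eta(\lambda_i^{(m)})\to S(\rho_k)$ in $[0,\infty]$.
The claim follows from
\[
 S(\rho_k^{(m)})=t_m^{-1}\sum_i\eta(\lambda_i^{(m)})+\ln t_m .\qedhere
\]
\end{proof}

\end{document}
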